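# Bounded Plurisubharmonic Functions on Galois Coverings of Algebraic Manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $Y$ be a complex projective manifold and $\tilde Y\to Y$ a connected Galois covering with group $\Gamma$. We call $\tilde Y$ *parabolic* if every bounded plurisubharmonic (psh) function on it is constant. For $\dim Y=1$ a theorem of Varopoulos [18] says that this happens exactly if $\Gamma$ is virtually $\{1\}$, $\mathbb Z$ or $\mathbb Z^2$. His theorem is about subharmonic functions, and in higher dimension it puts no restriction on $\Gamma$. See Lin and Zaidenberg [10] for a survey of both settings.

Every finitely generated virtually abelian group does occur (Section 6). It is natural to ask whether $\Gamma$ must always be virtually nilpotent. As in Gromov's theorem on polynomial growth, the first obstacle is a problem of Burnside type:

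*Can the group of a parabolic covering be an infinite torsion group, or an infinite simple group?*

The answer is no. Call a group *virtually indicable* if a subgroup of finite index maps onto $\mathbb Z$. We show that **the group of a parabolic covering of a projective manifold is finite or virtually indicable**. The same holds over a quasi-projective manifold if the local monodromies at infinity are finite. In particular:

a) Every covering of a quasi-projective manifold whose Galois group is an infinite torsion group carries a non-constant bounded psh function. This includes the torsion groups of intermediate growth of Grigorchuk [6].

b) A finitely generated just infinite group is the group of a parabolic covering of a projective manifold if and only if it is virtually abelian.

We do not prove virtual nilpotence in general. The kernel of a map onto $\mathbb Z$ corresponds to a base which is no longer algebraic, so our argument cannot be iterated.

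The closest results known to us restrict the fundamental groups of special varieties (OpenAI [14], Jiang and Li [7]). They do not apply here, because the base of a parabolic covering may be of general type. As in [7], we work with an infinite quotient over a base of minimal dimension. Section 3 is a variant of Mok's fibration theorem [12].

The proof is a descent on a scale $T$, using random psh functions which depend on Gaussian fields on $\Gamma$. Functions which vary at scale $T$ yield Monge–Ampère mass at that scale. This mass forces certain extremal functions to vary at a much smaller scale. The exponents do not deteriorate along the way, so we eventually contradict the Harnack inequality of a parabolic manifold. The paper ends with the proofs of a) and b) and an example.

## 2. Capacity and growth

We begin by describing what a counterexample would look like. Note that parabolicity passes to complements of proper analytic subsets and to holomorphic images.

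**Definition.** A connected Galois covering $\tilde Y\to Y$ with group $\Gamma$ is *exceptional* if:

1. $Y$ is an affine manifold and $\tilde Y$ is parabolic.
2. $\Gamma$ is infinite and not virtually indicable.
3. There are a projective manifold $X$, a connected $\Gamma$-covering $\tilde X\to X$, a Zariski-open set $X^\circ$ and a surjective smooth morphism $p:X^\circ\to Y$ with $\tilde X^\circ=p^*\tilde Y$.

Until the theorem in Section 5 we assume that exceptional coverings exist, and we fix one with $n=\dim Y$ minimal. After blowing up, $X\setminus X^\circ$ is a normal crossing divisor. Fix a Kähler form $\omega$ on $X$ and a finite symmetric generating set $S$ of $\Gamma$, with word length $|\gamma|$. The constants $C,c>0$ never depend on the parameters $R,T$ below, nor on the functions and weights considered.

Embed $Y$ in an affine space and put $\rho=\log(1+|z|^2)$. For large $R$ the inclusion of $\{\rho<R\}$ in $Y$ is a homotopy equivalence. Its preimage $W\subset\tilde Y$ is then a connected Stein manifold. Let $\mathcal P$ be the set of bounded negative psh functions on $W$. For $u\in\mathcal P$ the function $g_u=-\log(-u)$ satisfies
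$$dd^cg_u\ge dg_u\wedge d^cg_u.\tag{1}$$
Fix a closed coordinate ball $K\subset\tilde Y$ and a slightly larger open ball $K'$ which injects into $Y$. Let $h_u(\gamma)$ and $f_u(\gamma)$ be the mean values over $K$ of $-u\circ\gamma$ and $\log(-u\circ\gamma)$. Then $e^{f_u}\le h_u$.

**Lemma 1.** *There are numbers $\eta(R)$ tending to $0$ as $R\to\infty$ such that $|f_u(s)-f_u(e)|\le\eta(R)$ for $u\in\mathcal P$, $s\in S$. For large $R$ we also have $-u\ge h_u(e)/2$ on $K$.*

*Proof.* Let $R_j\to\infty$ and normalize $u_j$ by $\sup_Ku_j=-1$. Every $L^1_{loc}$-limit is a psh function on $\tilde Y$ bounded above, hence constant. By Hartogs' lemma the constant is $-1$, and $u_j\le-1/2$ on any given compact set for large $j$. Both assertions follow. ∎

From now on $R$ is large. For finite $E\subset\Gamma$ let $u_E$ be the decreasing limit of the relative extremal functions of $EK$ in strictly pseudoconvex domains exhausting $W$. For infinite $E$ take the decreasing limit over its finite subsets. If $E\neq\emptyset$, then $u_E\in\mathcal P$ and $u_E\ge -1$, with equality on $EK$. Put $u_\emptyset=0$ and $h_E=h_{u_E}$.

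A *mixed measure* is an average of finitely many measures $dd^cg_{u_1}\wedge\dots\wedge dd^cg_{u_n}$ with $u_i\in\mathcal P$.

**Lemma 2.** *For every mixed measure $m$ and every finite set $E$,*
$$\sum_\gamma m(\gamma K)\,h_E(\gamma)^{n+1}\le C|E|.$$

*Proof.* We integrate by parts in the manner of Błocki [3]. Let $u$ be the extremal function of $EK$ in a strictly pseudoconvex domain containing $EK'$. It is continuous and vanishes at the boundary. Since capacity is monotone and subadditive [1], $\int(dd^cu)^n\le|E|\operatorname{Cap}(K,K')$.

Put $\varphi=\max(-u-\varepsilon,0)$. Assume first that $u$ and $g=g_{u_i}$ are smooth, and let $\Theta$ be a closed positive $(n-1,n-1)$-form. For $j\ge1$, Stokes' theorem, the Cauchy–Schwarz inequality and (1) give
$$\int\varphi^{j+1}dd^cg\wedge\Theta\le(j+1)^2\int\varphi^{j-1}d\varphi\wedge d^c\varphi\wedge\Theta=\frac{(j+1)^2}{j}\int\varphi^j\,dd^cu\wedge\Theta.$$
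Applying this $n$ times, we get $\int\varphi^{n+1}dm\le C\int\varphi\,(dd^cu)^n$. This inequality extends to the non-smooth case by decreasing regularization [5], [1]. Now let $\varepsilon\to0$, let the domain grow, and use Lemma 1. ∎

**Lemma 3.** *$\Gamma$ has subexponential growth. Every finite-dimensional linear representation of a subgroup of finite index has finite image.*

*Proof.* The mixed measure with all $u_i=\rho-R$ satisfies
$$m(\gamma K)\ge cR^{-n}\quad\text{for all }\gamma.\tag{2}$$
Lemma 1 gives $h_{\{e\}}(\gamma)\ge e^{-\eta(R)|\gamma|}$. By Lemma 2 the ball of radius $r$ has at most $CR^ne^{(n+1)\eta(R)r}$ elements. As $R$ is arbitrary, the growth is subexponential.

By the theorems of Tits [17] and Milnor–Wolf, a finitely generated linear group of subexponential growth is virtually nilpotent. It is therefore finite or virtually indicable. ∎

## 3. Pluriharmonic maps

This section is the only place where the minimality of $n$ is used. We say that a pluriharmonic map on $\tilde X$ *comes from* $\tilde Y$ if on $\tilde X^\circ$ it is the pull-back of a pluriharmonic map on $\tilde Y$.

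**Lemma 4.** *Let $\Gamma$ act by affine isometries on a real Hilbert space $H$. Let $y:\tilde X\to H$ be a non-constant equivariant pluriharmonic map which comes from $\tilde Y$. Then $\partial y$ has generic rank $n$.*

*Proof.* We may assume that the differences $y(x)-y(x')$ span a dense subspace. Let $\pi$ be the linear part of the action. We claim:

$(*)$ No non-zero finite-dimensional subspace of $H$ is $\pi$-invariant under a subgroup of finite index.

Otherwise, by Lemma 3, some $c\ne0$ is fixed by a subgroup $\Gamma_0$ of finite index. The periods of $\langle y,c\rangle$ form a homomorphism $\Gamma_0\to\mathbb R$, which must vanish. So $\langle y,c\rangle$ descends to the compact manifold $\tilde X/\Gamma_0$ and is constant. This forces $c=0$.

Let $k\ge1$ be the generic rank, and suppose $k<n$. On the Zariski-open set $X^+\subset X$ where the rank is $k$, the kernel of $\partial y$ is a holomorphic foliation. It carries the real-analytic transverse Kähler form $\omega_y=i\langle\partial y,\bar\partial y\rangle$.

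*Step 1. A germ $v$ of a transverse holomorphic vector field with $dy(v)=0$ is zero.* Here $v$ is regarded as a real field. The holomorphic map $\partial y(v)$ has real part zero, so it is a constant $ic$ with $c\in H$. By analytic continuation, $ic$ lies in the image of $\partial y$ at every point of $\tilde X^+$. The vectors $c$ with this property form an invariant subspace of finite dimension. Hence $c=0$ by $(*)$, and $v=0$.

*Step 2. A small transversal meets each leaf in a bounded number of points.* Take a transversal $D$ through a point $x_0$ and lift it to $\tilde X^+$. Let $D_1\subset D_2$ be geodesic balls around $x_0$ of radii $\delta$ and $10\delta$, with $\delta$ very small. If two points of $D_1$ lie on the same leaf of $X^+$, holonomy gives a germ $\phi$ of a holomorphic isometry with
$$y\circ\phi=\gamma\cdot y\quad\text{for some }\gamma\in\Gamma.$$
In normal coordinates $\phi$ is linear. By analyticity it extends to a holomorphic isometric embedding $D_2\to D$ satisfying the same identity. It suffices to show that only finitely many embeddings arise in this way.

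Otherwise a sequence of distinct ones $\phi_j$ converges. The maps $\psi_j=\phi_{j+1}^{-1}\phi_j\neq\mathrm{id}$ tend to the identity near $x_0$ and satisfy $y\circ\psi_j=\gamma_jy$. Let $\varepsilon_j$ be the distance of the 1-jet of $\psi_j$ at $x_0$ from that of the identity. Along a subsequence, $(\psi_j-\mathrm{id})/\varepsilon_j$ converges to a non-zero holomorphic Killing field $v$.

Given a path in $\tilde X^+$, the germs $\psi_j$ with $j$ large can be continued along it by means of normal coordinates and foliated charts. The continuation depends smoothly on the initial 1-jet, and the identity $y\circ\psi_j=\gamma_jy$ persists. So $v$ continues along every path, and each branch satisfies
$$dy(v)=\lim_j(\gamma_jy-y)/\varepsilon_j=:\dot y.$$
The right side is single-valued. By Step 1 so is $v$.

The transverse holomorphic Killing fields on $\tilde X^+$ form a finite-dimensional $\Gamma$-module. Thus $v$ is fixed by a subgroup $\Gamma_0$ of finite index, and $\dot y(\gamma x)=\pi(\gamma)\dot y(x)$ for $\gamma\in\Gamma_0$. Since the $\gamma_j$ are isometries,
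$$\langle y(x)-y(x'),\dot y(z)-\dot y(z')\rangle=-\langle\dot y(x)-\dot y(x'),y(z)-y(z')\rangle.$$
As a function of $x$, the right side is bounded on a $\Gamma_0$-orbit. The left side is Lipschitz on $\tilde X$, so it is bounded everywhere. It is pluriharmonic and comes from $\tilde Y$, so it is constant. Therefore $\dot y$ is a constant $\Gamma_0$-fixed vector. By $(*)$ and Step 1 we get $v=0$, a contradiction.

*Step 3. A smaller exceptional covering.* The integral $\int_X\omega_y^k\wedge\omega^{\dim X-k}$ is finite. By Step 2 and Fubini's theorem, almost every leaf through $D_1$ has finite volume. Such a leaf has locally finitely many plaques, so it is closed in $X^+$. Its closure in $X$ is algebraic by the theorems of Bishop [2] and Chow.

The foliation on $X$ is algebraic, and on $X^\circ$ it is the pull-back of the foliation $\ker\partial y$ on $Y$. So the latter is algebraic too, and its algebraic leaves fill a set of positive measure. Chow varieties have countably many components, so its general leaves are the fibres of a rational map. After shrinking, this map is a smooth morphism $Y_1\to Y'$ and a topological fibre bundle with connected fibres. Here $Y_1\subset Y$ is Zariski-open and $Y'$ is affine of dimension $k$.

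Let $N\lhd\Gamma$ be the image of the fundamental group of a fibre. It stabilizes each component of each lifted fibre, and $y$ is constant on these components. So $y$ is $N$-invariant. As $y$ is not constant, $\tilde X/N$ is not compact, and $\Gamma/N$ is infinite. The $\Gamma/N$-covering of $Y'$ is a holomorphic image of $\tilde Y_1$, hence parabolic. It is therefore exceptional, with $\tilde X/N$ in condition 3. This contradicts the minimality of $n$. ∎

## 4. Gaussian fields

Next we collect the probabilistic tools. The group $\Gamma$ is infinite and amenable, so it does not have property (T). By a theorem of Mok and Korevaar–Schoen ([11], [9]; see also [15]) it has a non-zero *harmonic cocycle* $b$ for some orthogonal representation $\pi$:
$$b(\gamma\delta)=b(\gamma)+\pi(\gamma)b(\delta),\qquad\sum_{s\in S}b(s)=0.$$
By Lemma 3 and condition 2, a cocycle in a finite-dimensional representation is a coboundary. A harmonic coboundary is zero. So we may assume that $\pi$ has no non-zero finite-dimensional subrepresentation.

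Let $\xi_t$ be the simple random walk on $(\Gamma,S)$ started at $e$. Then $b(\xi_t)$ is a martingale with bounded increments. We normalize it by $\mathbb E|b(\xi_t)|^2=t$.

A *field* is a function $a:\Gamma\to\mathbb R$. The group acts on fields by $(a\gamma)(x)=a(\gamma x)$. Let $G$ be the standard Gaussian process on the Hilbert space of $\pi$. Let $Q$ be the distribution of the field
$$a(x)=a(e)+G(b(x)),$$
where $a(e)$ is distributed by Lebesgue measure, independently of $G$. By the cocycle identity, $Q$ is an invariant $\sigma$-finite measure. We also write $Q$ for its powers, on tuples of fields.

A *weight* on tuples $a=(a_1,\dots,a_J)$ is a function
$$w(a)=\prod_j(2\pi\ell_j^2)^{-1/2}e^{-a_j(e)^2/2\ell_j^2},\qquad\text{and we put}\quad\tau(w)=\sum_j\ell_j^{-2}.$$
The case $J=0$, $w=1$ is allowed. The measure $wQ$ is a centred Gaussian probability measure. We denote it by $\mathbb P_w$ and its expectation by $\mathbb E_w$.

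**Lemma 5.** *Let $\tau=\tau(w)$ and $\Lambda_\gamma(a)=\log w(a\gamma)-\log w(a)$. Then*
$$\int|w(a\gamma)-w(a)|\,dQ\le|b(\gamma)|\sqrt\tau,\qquad\|\Lambda_\gamma\|_{L^q(\mathbb P_w)}\le C_q\big(|b(\gamma)|\sqrt\tau+|b(\gamma)|^2\tau\big).$$
*If $\tau\le1/T$ and $|\gamma|\le T^{1/10}$, then every bounded measurable $F$ satisfies*
$$|\mathbb E_wF(a\gamma)-\mathbb E_wF(a)|\le T^{-1/4}\mathbb E_w|F|+CT^{-100}\sup|F|.\tag{3}$$

*Proof.* We have $-\Lambda_\gamma=\sum_j(2a_j(e)\Delta_j+\Delta_j^2)/2\ell_j^2$. The $\Delta_j$ are Gaussian of variance $|b(\gamma)|^2$, independent of each other and of $a(e)$. This gives the second estimate, and Pinsker's inequality gives the first.

For (3), write $\mathbb E_wF(a\gamma)=\int F(a)w(a\gamma^{-1})\,dQ$. By the second estimate for $\gamma^{\pm1}$, the set where $|w(a\gamma^{-1})/w(a)-1|>T^{-1/4}$ has measure $O(T^{-100})$ for both densities. ∎

For $k$-tuples $z$ of fields, let $\Phi_r$ be the weight with all $\ell_j=r$. Put $P_tF(z)=\mathbb EF(z\xi_t)$.

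**Lemma 6.** *Fix integers $k,q\ge2$. For $r,t\ge1$,*
$$\|P_t\Phi_r\|_{L^q(Q)}\le C\,t^{-\frac k2(1-\frac1q)}.$$
*If moreover $j\le t$, $r^2\le t$ and $\lambda\ge1$, then $P_j\Phi_r\cdot Q$ gives mass at most $Ce^{-c\lambda^2}$ to $\{|z(e)|>\lambda^2\sqrt t\}$.*

*Proof.* The second claim follows from Gaussian tail bounds and the Azuma inequality in Hilbert space [16].

For the first we start from an observation of Erschler and Ozawa [4]. The representation $\pi\otimes\pi$ has no invariant vector. The mean ergodic theorem, applied to the average of the vectors $b(s)\otimes b(s)$, therefore gives
$$\mathbb E\langle b(\xi_m),v\rangle^2\le\varepsilon_m\,m|v|^2\quad\text{for all }v,\qquad\varepsilon_m\to0.$$
Let $V$ be an affine subspace of dimension at most $q$. Put $N=k/2$ and $D_t=A+\operatorname{dist}(b(\xi_t),V)^2$. Taylor's formula yields
$$\mathbb E(D_{t+m}^{-N}\mid\xi_t)-D_t^{-N}\le D_t^{-N-1}\big(-Nm(1-q\varepsilon_m)+2N(N+1)m\varepsilon_m+C_mA^{-1/2}\big).$$
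Choose $m$ and then $A$ so that the bracket is at most $-1$. By Jensen's inequality $x_t=\mathbb ED_t^{-N}$ satisfies $x_{t+m}\le x_t-x_t^{1+1/N}$. Hence, uniformly in $V$,
$$\mathbb E\big(1+\operatorname{dist}(b(\xi_t),V)^2\big)^{-k/2}\le Ct^{-k/2}.\tag{4}$$

Now take independent copies $\xi^1,\dots,\xi^q$ of $\xi_t$. Let $d_i$ be the distance of $b(\xi^i)$ from the affine span of its predecessors. Given the walks, put $X_i=G(b(\xi^i))+rZ_i$ with independent standard Gaussians $Z_i$. Then $\int\prod_i\Phi_r(z\xi^i)\,dQ$ is the $k$-th power of the density of $(X_i-X_1)_{i\ge2}$ at $0$. The successive conditional variances are at least $r^2+d_i^2$. So this integral is at most $\prod_{i\ge2}(r^2+d_i^2)^{-k/2}$. Take expectations and apply (4) $q-1$ times. ∎

## 5. The descent

A *random function* is a measurable map $a\mapsto u_a\in\mathcal P$ on tuples of fields with $u_{a\gamma}=u_a\circ\gamma$. Write $f_a=f_{u_a}$ and $g_a=g_{u_a}$. We will alternate between two statements.

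**A(T).** There are a weight $w$ with $\tau(w)\le T^{-1}$, a random function and an $s\in S$ such that $\mathbb E_w|f_a(s)-f_a(e)|\ge T^{-7}$.

**B(T).** There are a weight $w$ with $\tau(w)\le T^{-1/2}$ and a mixed measure $m_a$, formed from finitely many random functions, such that $\mathbb P_w\big(m_a(K)<T^{-26n}\big)\le T^{-1/10}$.

**Lemma 7.** *Let $T$ be large and $R\ge T^{16}$. Let $w,u$ be as in A(T), and let $a^1,\dots,a^n$ be independent with law $\mathbb P_w$. Then with probability at least $T^{-8n}$,*
$$\int_Kdd^cg_{a^1}\wedge\dots\wedge dd^cg_{a^n}\ge T^{-17n}.\tag{5}$$

*Proof.* Suppose this fails for a sequence of data with $T\to\infty$. All limits below are taken along subsequences, and $\mathbb E=\mathbb E_w$.

*Step 1. Cut-off.* We regard $g_a$ as a function on part of $\tilde X^\circ$. The function $\rho\circ p$ grows at most logarithmically along $X\setminus X^\circ$. So there are logarithmic cut-off functions $\chi,\chi_1$ on $X$, supported in $\{\rho\circ p<R\}$, with Dirichlet integrals $O(1/R)$. We arrange that $\chi_1=1$ on $\operatorname{supp}\chi$ and that the sets $\{\chi=1\}$ exhaust $X^\circ$.

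Since $\omega$ is Kähler, (1) gives $\Delta g_a\ge|\nabla g_a|^2$. Thus $\int\varphi^2|\nabla g_a|^2\le4\int|\nabla\varphi|^2$ for test functions $\varphi$. Using $\chi_1$, we find for each compact $L\subset\tilde X$
$$\int_{L\cap\operatorname{supp}\chi}|\nabla g_a|^2\le C_L.\tag{6}$$
Choose a test function $\zeta\ge0$ on $\tilde X$ whose translates $\zeta_\gamma=\zeta\circ\gamma^{-1}$ sum to $1$. Put
$$\alpha_a=\chi\,\partial g_a,\qquad M(a)=\int\zeta|\alpha_a|.$$
Then $M\le C$ by (6). By the Poincaré inequality, $|f_a(s)-f_a(e)|\le C\sum M(a\gamma)$, with $\gamma$ in a fixed finite set. Hence (3) gives $\mathbb EM\ge cT^{-7}$.

*Step 2. The forms $\alpha_a$ are almost closed.* Put $I_\gamma(a)=\int\chi\,(\zeta_\gamma\nabla\zeta-\zeta\nabla\zeta_\gamma)\cdot\nabla g_a$. Only finitely many of these are non-zero, and $\mathbb E|I_\gamma|\le C\,\mathbb EM$. By (6),
$$\int\zeta\chi\,\Delta g_a=-\sum_\gamma I_\gamma(a)+O(R^{-1/2}).$$
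A change of variables gives $I_\gamma(a)=-I_{\gamma^{-1}}(a\gamma)$. So by (3) the sum has expectation $o(\mathbb EM)$. Also $R^{-1/2}\le T^{-8}=o(\mathbb EM)$.

Now $d\alpha_a=d\chi\wedge\partial g_a+\chi\bar\partial\partial g_a$, and the Levi form of $g_a$ is dominated by its trace. It follows that for every compact $L$
$$\mathbb E\int_L|d\alpha_a|=o(\mathbb EM).\tag{7}$$

*Step 3. A limit.* For $\lambda=1,\frac12,\frac13,\dots$ put $M_\lambda(a)=\sum_\gamma e^{-\lambda|\gamma|}M(a\gamma)$. Subexponential growth and (3) give
$$M_\lambda\le C_\lambda,\qquad\mathbb EM\le\mathbb EM_\lambda\le C_\lambda\mathbb EM,\qquad M_\lambda(as)\le e^\lambda M_\lambda(a)\quad(s\in S).$$
Consider $\beta=\alpha_a/M_\lambda(a)$ under the probability measure $\mathbb P'=M_\lambda\mathbb P_w/\mathbb EM_\lambda$. It satisfies $\int\zeta_\gamma|\beta|\le e^{\lambda|\gamma|}$. By (7), the local masses of $d\beta$ tend to $0$ in probability. Local bounds on the masses of $\beta$ and $\bar\partial\beta$ imply compactness in $L^1_{loc}$, by the Bochner–Martinelli formula. So the laws of $\beta$ converge to a probability measure $\sigma_\lambda$ on closed holomorphic 1-forms on $\tilde X$.

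This measure is not concentrated at $0$, because $\mathbb EM/\mathbb EM_\lambda\ge1/C_\lambda$. Each form in its support is $\partial v$ for a pluriharmonic function $v$ coming from $\tilde Y$. This is clear on $\tilde X^\circ$, and $\pi_1(\tilde X^\circ)\to\pi_1(\tilde X)$ is surjective. Normalize $v$ to vanish at a base point. Evaluation then defines a non-constant pluriharmonic map $y_\lambda:\tilde X\to L^2(\sigma_\lambda)$.

By the mean value property, $v(x)-v(x')=\Psi(\partial v)$ for a continuous real-linear functional $\Psi$ on $L^1_{loc}$. Thus
$$|y_\lambda(x)-y_\lambda(x')|^2=\lim\ \mathbb E\big[\Psi(\alpha_a)^2/M_\lambda(a)\big]\big/\,\mathbb EM_\lambda.$$
From $s^*\alpha_a=\alpha_{as}$ and (3) we obtain
$$|y_\lambda(sx)-y_\lambda(sx')|^2\le e^\lambda|y_\lambda(x)-y_\lambda(x')|^2\qquad(s\in S).$$

Rescale so that $\int\zeta|dy_\lambda|^2=1$ and let $\lambda\to0$. The kernels $\langle y_\lambda(x),y_\lambda(x')\rangle$ are locally uniformly bounded and pluriharmonic in each variable. So they converge smoothly to the kernel of a non-constant pluriharmonic map $y$ into a Hilbert space. This map comes from $\tilde Y$, and the distances $|y(x)-y(x')|$ are $\Gamma$-invariant. Hence $y$ is equivariant for an affine isometric action on its closed affine hull.

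By Lemma 4, $\partial y$ has rank $n$ somewhere. So does $\partial y_\lambda$ for some $\lambda$, which we now fix. There are then $\partial v_1,\dots,\partial v_n$ in the support of $\sigma_\lambda$ with $\partial v_1\wedge\dots\wedge\partial v_n\not\equiv0$.

*Step 4. Mass.* Suppose psh functions $G_i$ tend to $v_i$ in $L^1(K')$. The differences $G_i-v_i$ are psh. By Hartogs' lemma and the Chern–Levine–Nirenberg inequality, they tend to $0$ in capacity on compact subsets. Monge–Ampère products of uniformly bounded psh functions are continuous under convergence in capacity [19]. Therefore
$$\bigwedge_i dd^ce^{G_i}\longrightarrow e^{\sum v_i}\bigwedge_i dv_i\wedge d^cv_i,$$
and the limit has positive mass on the interior of $K$.

Apply this to $G_i=g_{a^i}/M_\lambda(a^i)-\text{const}$. When $G_i$ is close to $v_i$, (1) gives $dd^ce^{G_i}\le CM_\lambda(a^i)^{-2}dd^cg_{a^i}$ near $K$. So there are neighbourhoods $U_i$ of $\partial v_i$ such that, if $\beta(a^i)\in U_i$ for all $i$, the integral in (5) is at least $c\prod_iM_\lambda(a^i)^2$.

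We have $\mathbb P'(\beta\in U_i)\ge c$, while $\mathbb P'(M_\lambda<T^{-8})\le T^{-8}/\mathbb EM_\lambda\to0$. Moreover $\mathbb P_w\ge cT^{-7}\mathbb P'$. Hence the integral is at least $cT^{-16n}$ with probability at least $cT^{-7n}$. This contradicts our assumption. ∎

**Proposition 1.** *For large $T$ and $R\ge T^{16}$, A(T) implies B(T).*

*Proof.* Let $I=\lceil T^{1/3}\rceil$. Take independent copies $a^{i,j}$ of $a$ for $i\le n$, $j\le I$. The product weight has $\tau\le nI/T\le T^{-1/2}$. For a matrix of signs $\theta=(\theta_{ij})$ put
$$a^i_\theta=I^{-1/2}\sum_j\theta_{ij}\,a^{i,j}.$$
This operation commutes with $\Gamma$. For each $\theta$, the $a^i_\theta$ are independent with law $\mathbb P_w$. Let $m$ be the average of $\bigwedge_idd^cg_{a^i_\theta}$ over all $\theta$.

Let $Z$ be the proportion of those $\theta$ for which $(a^1_\theta,\dots,a^n_\theta)$ satisfies (5). By Lemma 7, $P=\mathbb EZ\ge T^{-8n}$. For two matrices $\theta,\theta'$ put $\kappa=\max_i|I^{-1}\sum_j\theta_{ij}\theta'_{ij}|$. The corresponding Gaussian vectors have correlation at most $\kappa$. By Nelson's hypercontractive inequality [13], both satisfy (5) with probability at most
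$$P^{2/(1+\kappa)}\le P^2\,T^{16n\kappa}.$$
For random signs, $\sqrt I\kappa$ has uniformly Gaussian tails. Hence $\operatorname{Var}Z\le CP^2I^{-1/2}\log T$. By Chebyshev's inequality, $Z\ge P/2$ outside a set of probability at most $T^{-1/10}$. In that case $m(K)\ge\frac12T^{-25n}\ge T^{-26n}$. ∎

**Proposition 2.** *For large $T$, B(T) implies A(r) for some $r$ with $T^{1/200}\le r\le T^{1/100}$.*

*Proof.* Let $w,m_a$ be as in B(T). Call $a$ *good* if $m_a(K)\ge T^{-26n}$. Adjoin a tuple $z$ of $k=6000n$ new fields, and write $x=(a,z)$.

*Step 1. An averaged form of Lemma 2.* For a measurable set $A$ put $E(x)=\{\gamma:x\gamma\in A\}$. We claim that
$$\int m_a(K)\,h_{E(x)}(e)^{n+1}dQ\le C\,Q(A).\tag{8}$$
Let $B,F\subset\Gamma$ be finite. For $\gamma\in F$ we have $h_{E(x\gamma)\cap B}(e)\le h_{E(x)\cap FB}(\gamma)$. Apply Lemma 2 to $E(x)\cap FB$ and integrate. By invariance of $Q$,
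$$|F|\int m_a(K)\,h_{E(x)\cap B}(e)^{n+1}dQ\le C\,|FB|\,Q(A).$$
Let $F$ run through Følner sets, and then let $B$ increase to $\Gamma$. This proves (8).

*Step 2. The new random function.* Put $r_0=T^{1/200}$. For $l\in\mathbb Z$ let $E_l(x)$ correspond to the set
$$A_l=\{\,2^l\le w(a)^{1/(n+2)}<2^{l+1},\ |z(e)|\le r_0\,\}.$$
These sets are empty for large $l$. Define
$$u_x=\sum_l2^{l+1}u_{E_l(x)},\qquad\varphi(x)=\min\big(1,\ e^{(n+2)f_x(e)}/w(a)\big).$$
On the invariant set where all $E_l(x)$ are empty, put $u_x=-1$ and $\varphi=0$ instead. Then $u_x$ is a random function, and $\varphi=1$ wherever $|z(e)|\le r_0$.

For numbers $0\le h_l\le1$ one has
$$\Big(\sum_l2^lh_l\Big)^{n+2}\le C\sum_l2^{l(n+2)}h_l^{n+1}.$$
Indeed, if the last sum is $L^{n+2}$, then $h_l\le\min\big(1,(2^{-l}L)^{(n+2)/(n+1)}\big)$. Together with (8) this gives
$$\int_{a\text{ good}}\varphi\,w\,dQ\le CT^{26n}r_0^k.\tag{9}$$

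*Step 3. The new scale.* Put $\mu(r)=\int_{a\text{ good}}\varphi\,w\,\Phi_r\,dQ$. Then $\mu(r_0)\ge c$, and $\mu(r)\le CT^{26n}(r_0/r)^k$ by (9). Choose $r\ge r_0$ maximizing $r\mu(r)$, and write $\mu=\mu(r)$. By the choice of $k$,
$$r\le T^{1/100},\qquad\mu\ge1/r.$$
Put $t=\lceil r^{2+2/k}\rceil$ and $r'=\sqrt t\,(\log r)^2$. Maximality gives $\mu(r')\le\mu\,r^{-1/k}$.

*Step 4. Decay along the random walk.* Let $x$ have law $w\Phi_rQ$, independently of the walk. For $j\le t$ the point $x\xi_j$ has density $P_j(w\Phi_r)$. By Lemma 5 this differs in $L^1$ from $w\,P_j\Phi_r$ by at most $\sqrt{t\,\tau(w)}\le T^{-1/5}$. For the latter density, $a$ fails to be good with probability at most $T^{-1/10}$. By Lemma 6, $|z(e)|>r'$ has probability at most $Ce^{-c\log^2r}$. All three errors are $O(r^{-10})$.

Hölder's inequality and Lemma 6, with $q=4k$, give
$$\int_{a\text{ good},\ |z(e)|\le r'}\varphi\,w\,P_t\Phi_r\,dQ\le C\big(r'^k\mu(r')\,t^{-k/2}\big)^{1-1/q}\le C(\log r)^{2k}\,r^{-1/(2k)}\mu.$$
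Thus $\mathbb E\varphi(x\xi_t)\le\mu/2$, whereas $\mathbb E\varphi(x)\ge\mu$. So there are $j<t$ and $s\in S$ with
$$\mathbb E|\varphi(x\xi_js)-\varphi(x\xi_j)|\ge\mu/(2t)\ge2r^{-4}.$$

*Step 5. Conclusion.* Where $|z(e)|\le r'$, we have $P_j\Phi_r\le\sup\Phi_r\le C(r'/r)^k\Phi_{r'}\le r^2\Phi_{r'}$. Put $w'=w\Phi_{r'}$. By the error bounds of Step 4,
$$\mathbb E_{w'}|\varphi(xs)-\varphi(x)|\ge r^{-6}.$$
On the other hand,
$$|\varphi(xs)-\varphi(x)|\le(n+2)|f_x(s)-f_x(e)|+|\Lambda_s(a)|.$$
By Lemma 5, $\mathbb E_w|\Lambda_s|\le CT^{-1/4}\le Cr^{-25}$. Hence $\mathbb E_{w'}|f_x(s)-f_x(e)|\ge r^{-7}$. Finally $\tau(w')=\tau(w)+k/r'^2\le1/r$. This is A(r). ∎

**Theorem.** *Let $Y$ be the complement of a simple normal crossing divisor, possibly empty, in a connected projective manifold $\bar Y$. Let $\tilde Y\to Y$ be a connected Galois covering with group $\Gamma$. Assume that the monodromy around each component of the divisor has finite order.*

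*If $\tilde Y$ is parabolic, then $\Gamma$ is finite or virtually indicable.*

*Proof.* First we show that exceptional coverings do not exist. Otherwise the results above apply to a minimal one. Let $T_0>1$ be so large that Propositions 1 and 2 hold for $T\ge T_0$. Choose $R$ large, with $\eta(R)<T_0^{-7}$ and $T_1=R^{1/16}\ge T_0$. By (2), B($T_1$) holds with the trivial weight.

Suppose B($T_j$) holds with $T_0\le T_j\le T_1$. Proposition 2 gives A($T_{j+1}$) for some $T_{j+1}\le T_j^{1/100}$. Lemma 1 then shows $T_{j+1}^{-7}\le\eta(R)$, so $T_{j+1}>T_0$. Proposition 1 gives B($T_{j+1}$). We obtain an infinite sequence with $T_0<T_{j+1}\le T_j^{1/100}$, which is absurd.

Now suppose the theorem fails for $\tilde Y\to Y$. Let $d$ be a common multiple of the orders of the local monodromies. Kawamata's covering lemma [8] gives a finite surjection $X\to\bar Y$ from a projective manifold under which each boundary component pulls back to a multiple of $d$. The pulled-back covering has trivial local monodromies, so it extends over $X$.

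Its monodromy group $\Gamma_0$ has finite index in $\Gamma$. Replace $\Gamma$ by $\Gamma_0$, and $Y$ by a sufficiently small affine Zariski-open subset of $\tilde Y/\Gamma_0$. The resulting covering is exceptional, a contradiction. ∎

## 6. Consequences and examples

It remains to derive a) and b).

**Corollary 1.** *A connected Galois covering of a quasi-projective manifold whose group is an infinite torsion group carries a non-constant bounded psh function.*

*Proof.* All local monodromies are finite, and a torsion group is not virtually indicable. ∎

**Corollary 2.** *Let $X$ be a projective manifold with infinite fundamental group. If no finite étale covering of $X$ has a non-zero holomorphic 1-form, then the universal covering of $X$ carries a non-constant bounded psh function.*

*Proof.* By Hodge theory, $\pi_1(X)$ is not virtually indicable. ∎

**Corollary 3.** *A finitely generated just infinite group is the group of a parabolic covering of a projective manifold if and only if it is virtually abelian.*

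*Proof.* Suppose $\Gamma$ occurs. By the theorem, some normal subgroup of finite index has infinite abelianization. Its commutator subgroup is normal in $\Gamma$ and of infinite index, hence trivial.

Conversely, let $\Gamma$ be any finitely generated virtually abelian group, and let $\Lambda\simeq\mathbb Z^d$ be normal of finite index. Then $\Gamma$ acts affinely on $\Lambda\otimes\mathbb R$, with $\Lambda$ acting by translations. So it acts on $(\Lambda\otimes\mathbb C)/i\Lambda\simeq(\mathbb C^*)^d$. Serre's construction gives a connected projective manifold $Z$ on which $\Gamma/\Lambda$ acts freely. The group $\Gamma$ acts freely and properly on the parabolic manifold $(\mathbb C^*)^d\times Z$. The quotient is projective, being a finite quotient of $(\mathbb C/\mathbb Z[i])^d\times Z$. ∎

**Example.** The theorem fails over general compact complex manifolds. Let $\Gamma$ be a cocompact lattice in $SL_3(\mathbb C)$. Bounded psh functions on $SL_3(\mathbb C)$ are constant on the cosets of complex one-parameter subgroups, hence constant. So $SL_3(\mathbb C)\to SL_3(\mathbb C)/\Gamma$ is a parabolic covering. But $\Gamma$ is infinite and has property (T), so it is not virtually indicable.
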